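# Quantum ergodicity on large manifolds of variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any closed manifold of negative curvature, and let $(M_N)$ be an expanding family of finite covers converging to the universal cover. We prove quantum ergodicity for the eigenfunctions of $M_N$ in every fixed spectral window above a threshold depending only on $M$. The limiting density is the local density of states of the universal cover. There is no restriction on the dimension or the pinching, and any smooth potential on $M$ may be added. The proof carries Anantharaman's non-backtracking method from graphs to manifolds.

## 1. Introduction

### 1.1.

The quantum ergodicity theorem [Sh, Ze, CdV] concerns one manifold and eigenvalues tending to infinity. In a second regime, the eigenvalues stay in a fixed window and the space grows. This regime was introduced for regular graphs in [ALM], and Le Masson and Sahlsten [LS] carried it to hyperbolic surfaces. Later work covers locally symmetric spaces of rank one [ABL] and of higher rank [BMMP], pseudolocal observables [ASa], and certain potentials on hyperbolic surfaces [HLMSU]. In all these results on manifolds the metric is locally symmetric.

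On graphs, the symmetry assumption has been removed. Anantharaman [An] treated anisotropic walks by means of the Green function of the covering tree. This led to the theorem of Anantharaman and Sabri [AS] on tree-like graphs. Bordenave, Letrouit and Sabri [BLS] treat Schreier graphs with other limits. Both [AS] and [BLS] make spectral assumptions on the limit.

For manifolds of variable curvature the problem has remained open. There is no Fourier transform, and the Green function cannot be computed by cutting an edge. The published results on absolute continuity of the spectrum require special geometry (see [BMP]), and the description of the Green function in [LL] stops at the bottom of the spectrum. Here we prove quantum ergodicity for covers of an arbitrary closed negatively curved manifold, in windows above a fixed energy, with no spectral assumption on the limit.

### 1.2.

Let $M=\Gamma\backslash X$ be a smooth closed connected manifold of dimension $n\ge2$ and negative sectional curvature, with universal cover $X$. Let $V\in C^\infty(M,\mathbb R)$. We write $P=-\Delta+V$ for the operator on $M$ and on all its covers. Let $M_N=\Gamma_N\backslash X$ be a sequence of connected covers, indexed by their degree $N\to\infty$. We assume:

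**(EXP)** The first nonzero Laplace eigenvalue of $M_N$ is bounded away from $0$.

**(BST)** For every $r$, the points of $M_N$ with injectivity radius less than $r$ have total volume $o(N)$.

Let $(\psi_j)$ be any orthonormal eigenbasis of $P$ on $M_N$, with eigenvalues $\lambda_j$. Let $\mathcal N(I)$ be the number of $\lambda_j$ in $I$.

**Theorem 1.** *There is $E_0=E_0(M,V)$ with the following properties. On $(E_0,\infty)$ the spectral measure of $P$ on $X$ is $\Pi_E\,dE$, where $\Pi_E$ has a smooth kernel and $\varrho_E(x)=\Pi_E(x,x)$ is not identically zero. Assume (EXP) and (BST). For every compact interval $I\subset(E_0,\infty)$ of positive length, and all measurable functions $a_N$ on $M_N$ with $|a_N|\le1$,*
$$\frac1{\mathcal N(I)}\sum_{\lambda_j\in I}\left|\int_{M_N}a_N|\psi_j|^2-\frac{\int_{M_N}a_N\,\varrho_{\lambda_j}}{\int_{M_N}\varrho_{\lambda_j}}\right|^2\longrightarrow0 .$$

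Functions may be replaced by operators. An operator $A$ on $L^2(X)$ has *range at most $D$* if $1_YA1_{Y'}=0$ whenever $d(Y,Y')>D$. If it commutes with $\Gamma_N$, it acts on $L^2(M_N)$. For a bounded fundamental domain $\mathcal D_N$ of $\Gamma_N$, put
$$\langle A\rangle_E=\frac{\operatorname{Tr}(1_{\mathcal D_N}A\,\Pi_E1_{\mathcal D_N})}{\int_{M_N}\varrho_E}.$$

**Theorem 2.** *Keep the assumptions of Theorem 1 and fix $D$. Let $A_N$ be operators on $L^2(X)$ commuting with $\Gamma_N$, of norm at most $1$ and range at most $D$. Then*
$$\frac1{\mathcal N(I)}\sum_{\lambda_j\in I}\big|\langle\psi_j,A_N\psi_j\rangle-\langle A_N\rangle_{\lambda_j}\big|^2\longrightarrow0 .$$

**Remark 1.1.** The threshold $E_0$ does not depend on the covers, and $I$ is fixed. We prove nothing about windows below $E_0$, and we obtain no rate of convergence.

**Remark 1.2.** Conditions (EXP) and (BST) depend only on the groups $\Gamma_N$, not on the metric. They hold with high probability for random covers of a closed orientable surface of genus at least two [MNP, MP]. So the theorems apply to random covers of every negatively curved metric on such a surface.

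### 1.3. Non-backtracking waves

In [An, §7], the ratio $\zeta$ of the Green function at the two ends of an edge turns the eigenvalue equation into a non-backtracking one. The modulus of $\zeta$ defines a measure on the boundary of the tree, and its phase produces cancellation. On a manifold, $\zeta$ becomes a vector field solving the Riccati equation $\operatorname{div}\zeta+\zeta\cdot\zeta=V-z$. We know of no published construction of it inside the spectrum, so we give one.

Write $R(z)=(P-z)^{-1}$ on $L^2(X)$ and $\nu_y=\nabla d(\cdot,y)$. Let $(y|y')_x$ be the Gromov product, and fix $o\in X$.

**Theorem 3.** *There are $E_0$ and $\alpha>0$ such that every $E>E_0$ is the centre of a complex disc $U$ with the following property. There are nowhere vanishing functions $h_y=h_y^z\in C^2(X)$, for $y\in X$, holomorphic in $z\in U$, with $h_{\gamma y}\circ\gamma=h_y$ for $\gamma\in\Gamma$, such that:*

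*(a) The fields $\zeta_y=\nabla h_y/h_y$ satisfy $|\zeta_y(x)-\zeta_{y'}(x)|\le Ce^{-\alpha(y|y')_x}$, uniformly on $U$.*

*(b) $(P-z)h_y$ vanishes outside $B(y,6)$. If $\operatorname{Im}z>0$, then $h_y\in L^2(X)$. If $z$ is real, then $\operatorname{Im}\zeta_y\cdot\nu_y>0$ outside $B(y,6)$.*

*(c) For compactly supported $\varphi\in L^2(X)$, the function $R(z)\varphi\in L^2_{\rm loc}$ continues holomorphically from $\operatorname{Im}z>0$ to $U$. Away from the support of $\varphi$, the quotient $R(z)\varphi/h_o^z$ extends to $U\times\partial X$, jointly continuously.*

Both roles of $\zeta$ in [An] survive. Cancellation of the phase, which here comes from exponential mixing [Do, Li], lets us solve the Riccati equation. The modulus gives a boundary measure, built in the manner of Patterson and Sullivan [Su], and its ergodic properties make the quantum variance vanish. The Hilbert space of invariant kernels is taken from [An, §§2, 5]. The ergodicity argument is of a known type [Ja, BF], related to the irreducibility of boundary representations [BM].

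**Outline of the paper.** Sections 2 and 3 fix notation and reduce Theorem 2 to a statement on $X$. Section 4 proves that statement, assuming Theorem 3. Section 5, which does not depend on Sections 3 and 4, proves Theorem 3.

## 2. Notation and basic facts

### 2.1. The universal cover

We scale the metric so that the curvature is at most $-1$. Let $\bar X=X\cup\partial X$, and let $\mathcal D$ be a bounded fundamental domain of $\Gamma$. Scalar products in $L^2$ are antilinear in the first variable. The dot product of complex vectors is bilinear.

The following facts are standard [BH]. The product
$$(y|y')_x=\tfrac12\big(d(x,y)+d(x,y')-d(y,y')\big)$$
is $1$-Lipschitz in $x$ and extends continuously to $y,y'\in\bar X$. Triangles are uniformly thin. The sphere $\partial X$ is connected, and $\Gamma$ acts minimally on it. Comparison with the hyperbolic plane gives
$$|\nu_y(x)-\nu_{y'}(x)|\le2e^{-(y|y')_x},\qquad \nabla\nu_y\ge1\ \text{ on }\nu_y^\perp. \tag{2.1}$$

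A function whose gradient is $O(e^{-\alpha d(o,x)})$ extends continuously to $\bar X$, with a uniform modulus of continuity. To see this, integrate along $[x,x']$, whose distance from $o$ is at least $(x|x')_o$. By Theorem 3(a), this applies to $\log(h_y/h_o)$. Hence
$$b_y(\xi)=\lim_{x\to\xi}\frac{h_y(x)}{h_o(x)} \tag{2.2}$$
exists, is nonzero, and is continuous in $(z,\xi)$.

### 2.2. The spectral density

By Theorem 3(c) and the uniform boundedness principle, $1_YR(z)1_Y$ continues holomorphically in operator norm for every bounded $Y$. Put $\Pi_E=\pi^{-1}\operatorname{Im}R(E+i0)$. By Stone's formula, this is the density of the spectral measure on $(E_0,\infty)$. Since $(P-E)\Pi_E=0=\Pi_E(P-E)$, its kernel is smooth and depends continuously on $E$.

Let $z=E+i\eta$ and $f_z=(P-z)h_o$. Then $h_o=R(z)f_z$. By Green's formula and Theorem 3(b), as $\eta\downarrow0$,
$$\eta\|h_o\|^2=\operatorname{Im}\langle f_z,h_o\rangle\longrightarrow\int_{\partial B(o,7)}|h_o|^2\operatorname{Im}\zeta_o\cdot\nu_o>0. \tag{2.3}$$
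This limit also equals $\pi\langle f_E,\Pi_Ef_E\rangle$. So the nonnegative operator $\Pi_E$ is nonzero, and $\varrho_E\not\equiv0$. Theorem 1 now follows from Theorem 2.

Call a function $F$ *local* if $F(\lambda)=\int k(t)\cos\big(t\sqrt{\lambda-\min V}\big)\,dt$ with $k\in C_c^\infty(\mathbb R)$. Then $F(P)$ has a smooth kernel and finite range.

## 3. Preparatory remarks

### 3.1. A random operator

Let $\Omega$ be the set of operators on $L^2(X)$ of norm at most $1$ and range at most $D$. It is compact and metrizable in the weak operator topology, and $\Gamma$ acts on it by conjugation. Let $\mathbb P_N$ be the law of $\gamma^{-1}A_N\gamma$, with $\gamma$ uniform in $\Gamma_N\backslash\Gamma$. It suffices to prove Theorem 2 along a subsequence on which $\mathbb P_N$ converges weakly to a $\Gamma$-invariant law $\mathbb P$.

*The law $\mathbb P$ is ergodic.* Indeed, (EXP) says that the Schreier graphs of $\Gamma_N\backslash\Gamma$, for a finite generating set $S$, are expanders [Br]. Thus
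$$\operatorname{Var}_{\mathbb P_N}(u)\le C\sum_{s\in S}\|u\circ s-u\|^2_{L^2(\mathbb P_N)}$$
for continuous $u$. This inequality passes to $\mathbb P$, and then to all $u\in L^2(\mathbb P)$.

Write $A$ for the random element of $\Omega$, and put
$$\mathsf a(E)=\frac{\mathbb E\operatorname{Tr}(1_{\mathcal D}A\Pi_E1_{\mathcal D})}{\int_M\varrho_E}.$$
For bounded $Y$, the operator $1_Y\Pi_E1_{\mathcal D}$ is continuous in $E$ in trace norm. Hence $\mathsf a$ is continuous, and $\langle A_N\rangle_E\to\mathsf a(E)$ uniformly on $I$.

### 3.2. Invariant kernels

Let $\mathcal H$ be the Hilbert space of $\Gamma$-equivariant random kernels on $X\times X$, with norm
$$\|K\|_{\mathcal H}^2=\mathbb E\int_{\mathcal D}\int_X|K(x,y)|^2\,dy\,dx .$$
By invariance of $\mathbb P$, we have $\|K^*\|_{\mathcal H}=\|K\|_{\mathcal H}$. So $K\mapsto e^{itP}Ke^{-itP}$ is a unitary group on $\mathcal H$, and $\mathbb E\operatorname{Tr}(1_{\mathcal D}\,\cdot\,1_{\mathcal D})$ is cyclic on products of two elements of $\mathcal H$.

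**Lemma 3.1.** *Let $F_1,F_2\in C_c(\mathbb R)$, and let each of $A',A''$ stand for $A$, $A^*$ or $1$. Then*
$$\frac1N\operatorname{Tr}_{M_N}\big(F_1(P)A_N'F_2(P)A_N''\big)\longrightarrow\mathbb E\operatorname{Tr}\big(1_{\mathcal D}F_1(P)A'F_2(P)A''1_{\mathcal D}\big).$$

*Proof.* The operators $A_N$ are uniformly bounded on $L^2(M_N)$, since their range is bounded. By local elliptic estimates, the norm $\sup_{\lambda\ge\min V}(1+|\lambda|)^n|F(\lambda)|$ controls both $N^{-1/2}\|F(P)\|_{HS(M_N)}$ and $\|F(P)\|_{\mathcal H}$. Local functions approximate $F_1,F_2$ in this norm, so we may assume that both are local.

Split the trace over the $N$ tiles $\gamma\mathcal D$. Each tile contributes a bounded amount. Where the injectivity radius is large, the contribution equals the corresponding one on $X$. By (BST), the left side is therefore the $\mathbb P_N$-expectation of the trace on the right, up to $o(1)$. This trace is continuous on $\Omega$, because the localized operators $F_i(P)$ are trace class. ∎

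In particular, $\mathcal N(I)/N\to\int_I\int_M\varrho_E\,dE>0$.

Fix a real $\vartheta\in C_c^\infty((E_0,\infty))$ equal to $1$ on $I$, and set
$$K_\eta=2\eta\int_0^\infty e^{-2\eta t}\,e^{itP}\vartheta(P)A\,\vartheta(P)e^{-itP}\,dt-(\vartheta^2\mathsf a)(P).$$
Form the same operator on $M_N$ with $A_N$. For $\lambda_j\in I$, its diagonal entries are $\langle\psi_j,A_N\psi_j\rangle-\mathsf a(\lambda_j)$. Bound their squares by the Hilbert–Schmidt norm, expand that norm, and apply Lemma 3.1. For every $\eta>0$ we get
$$\limsup_N\frac1N\sum_{\lambda_j\in I}\big|\langle\psi_j,A_N\psi_j\rangle-\mathsf a(\lambda_j)\big|^2\le\|K_\eta\|_{\mathcal H}^2. \tag{3.1}$$
By the mean ergodic theorem, $K_\eta$ converges in $\mathcal H$ as $\eta\downarrow0$. We have to show that the limit is zero.

## 4. The quantum variance

**Proposition 4.1.** *Let $E>E_0$ and $R=R(E+i\eta)$. For compactly supported $\varphi,\varphi'\in L^2(X)$, as $\eta\downarrow0$,*
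$$\eta\,\langle R\varphi',AR\varphi\rangle\longrightarrow\pi\,\mathsf a(E)\langle\varphi',\Pi_E\varphi\rangle\quad\text{weakly in }L^2(\mathbb P).$$

We first see that this implies Theorem 2. By Plancherel's formula in $t$, the first term of $\langle\varphi',K_\eta\varphi\rangle$ is
$$\frac\eta\pi\int_{\mathbb R}\langle R\vartheta(P)\varphi',AR\vartheta(P)\varphi\rangle\,dE .$$
By the spectral theorem, $\eta\int\|(\vartheta(P)-\vartheta(E))R\varphi\|^2dE\to0$. So we may replace $\vartheta(P)$ by $\vartheta(E)$.

The quantity $\eta\|R\varphi\|^2=\operatorname{Im}\langle\varphi,R\varphi\rangle$ is bounded on the support of $\vartheta$. Proposition 4.1 and dominated convergence then give $\langle\varphi',K_\eta\varphi\rangle\to0$ weakly in $L^2(\mathbb P)$. Thus the limit of $K_\eta$ is zero, and (3.1) proves Theorem 2.

### 4.1. A symbol on the boundary

Fix $E$, write $h=h_o^{E+i\eta}$, and take any sequence $\eta\downarrow0$. By (2.3), along a subsequence the measures $\eta|h|^2dx$ converge on $\bar X$ to a finite nonzero measure $\mu$. It is carried by $\partial X$, because $h$ stays locally bounded.

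For $f\in C(\bar X)$ we have, uniformly in $A\in\Omega$,
$$\eta^{1/2}\|[A,f]h\|\longrightarrow0. \tag{4.1}$$
Indeed, the norm of $[A,f]h$ on $B(x,1)$ is at most twice the oscillation of $f$ on $B(x,D+2)$ times the norm of $h$ on that ball. This oscillation tends to zero as $x\to\infty$. Sum the squares over a cover of bounded multiplicity.

After a further extraction, $\eta\langle h,fAh\rangle$ converges weakly in $L^2(\mathbb P)$ for every $f\in C(\bar X)$. Write $f$ as a product of two continuous functions of modulus $|f|^{1/2}$. By (4.1), the limit has norm at most $\int|f|\,d\mu$. It therefore equals $\int f\sigma\,d\mu$ for a bounded measurable map
$$\sigma:\partial X\longrightarrow L^2(\mathbb P).$$

Suppose that $u_\eta,u'_\eta$ are bounded in $L^2_{\rm loc}$, and that $u_\eta/h$ and $u_\eta'/h$ tend uniformly to $F,F'\in C(\partial X)$ as $\eta\to0$ and $x\to\partial X$. Extend $F$ continuously to $\bar X$. Then $\eta^{1/2}\|u_\eta-Fh\|\to0$, and likewise for $u'_\eta$. By (4.1),
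$$\eta\langle u'_\eta,fAu_\eta\rangle\rightharpoonup\int f\,\overline{F'}F\,\sigma\,d\mu,\qquad \eta\langle u'_\eta,fu_\eta\rangle\to\int f\,\overline{F'}F\,d\mu. \tag{4.2}$$
Apply this to $u_\eta=u'_\eta=h_{\gamma o}=h\circ\gamma^{-1}$, using (2.2), and change variables. We obtain
$$\gamma_*\mu=|b_{\gamma o}|^2\mu,\qquad \sigma(\gamma\xi)(A)=\sigma(\xi)(\gamma^{-1}A\gamma). \tag{4.3}$$
So $\sigma$ is equivariant for a unitary action of $\Gamma$. Also, $\mu$ has full support, by minimality.

**Lemma 4.2.** *The map $\sigma$ is $\mu$-almost everywhere constant.*

*Proof.* Fix $C_1\ge2$ larger than the distance from any point of $X$ to $\Gamma o$. Consider the shadows
$$S_\gamma=\{\xi\in\partial X:(o|\xi)_{\gamma o}\le C_1\}.$$
Let $\xi\in S_\gamma$, and let $x_t$ be the ray from $\gamma o$ to $\xi$. Then $(o|\gamma o)_{x_t}\ge t-C_1$. Integrating Theorem 3(a) along this ray gives
$$|b_{\gamma o}(\xi)|\asymp|h_{\gamma o}(\gamma o)/h_o(\gamma o)|\qquad(\xi\in S_\gamma), \tag{4.4}$$
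with constants independent of $\gamma$.

The shadows with $|d(o,\gamma o)-t|\le C_1$ cover $\partial X$ with bounded multiplicity, and their diameters tend to zero as $t\to\infty$. Let $Z$ be a compact set of positive measure. For large $t$, the shadows meeting $Z$ lie in an arbitrarily small neighbourhood of $Z$. Summing over them, we find shadows of positive measure for which $\mu(S_\gamma\setminus Z)/\mu(S_\gamma)$ is arbitrarily small.

Since $L^2(\mathbb P)$ is separable, there are compact sets $Z_k$ of positive measure on which $\sigma$ oscillates by at most $1/k$. Choose $\gamma_k\to\infty$ with $\mu(S_{\gamma_k}\setminus Z_k)/\mu(S_{\gamma_k})\le1/k$. By (4.3) and (4.4),
$$\mu\big(\gamma_k^{-1}S_{\gamma_k}\setminus\gamma_k^{-1}Z_k\big)\le C/k .$$
Along a subsequence, $\gamma_k^{-1}o\to\xi_0\in\partial X$. Then $\gamma_k^{-1}S_{\gamma_k}$ eventually contains the nonempty open set $O=\{\xi:(\xi_0|\xi)_o<1\}$.

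By equivariance, the essential oscillation of $\sigma$ on $\gamma_k^{-1}Z_k$ is at most $1/k$. Hence $\sigma$ is almost everywhere constant on $O$, and so on each translate of $O$. These translates cover the connected space $\partial X$, and $\mu$ has full support. The lemma follows. ∎

### 4.2. Proof of Proposition 4.1

By (4.3), the constant value of $\sigma$ is a $\Gamma$-invariant element of $L^2(\mathbb P)$. By ergodicity it is a number $\sigma_0$. Theorem 3(c) allows us to apply (4.2) to $R\varphi$ and $R\varphi'$. Since $\eta R^*R=\operatorname{Im}R$, this gives
$$\eta\langle R\varphi',AR\varphi\rangle\rightharpoonup\pi\sigma_0\langle\varphi',\Pi_E\varphi\rangle. \tag{4.5}$$

It remains to compute $\sigma_0$. Take a real local function $F$ with $F(E)=1$, and an orthonormal basis $(e_i)$ of $L^2(\mathcal D)$. The functions $\varphi_i=F(P)e_i$ have a common compact support, and $\sum\|\varphi_i\|^2<\infty$. By cyclicity of the trace,
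$$\sum_i\eta\,\mathbb E\langle R\varphi_i,AR\varphi_i\rangle=\mathbb E\operatorname{Tr}\big(1_{\mathcal D}A\,F(P)(\operatorname{Im}R)F(P)1_{\mathcal D}\big).$$
Note that $F(P)\Pi_E=\Pi_E$. By (4.5) and dominated convergence, the left side tends to $\pi\sigma_0\int_M\varrho_E$. The right side tends to $\pi\mathsf a(E)\int_M\varrho_E$. So $\sigma_0=\mathsf a(E)$, whatever the subsequence. ∎

## 5. Construction of the non-backtracking waves

Let $\lambda$ be a large real number, $|\kappa-\lambda|<\lambda^{-1/2}$, and $z=\kappa^2$. An integer $J>n$ will be fixed in §5.4. The letter $c$ denotes exponents depending only on $n$. Constants $C$ may depend on $J$ but not on $\lambda$. All statements are meant for $\lambda$ large, and $\nabla$ acts on the first variable.

### 5.1. Symbols

A *symbol* is a smooth $\Gamma$-invariant tensor $F(x;y)$, based at $x$, such that for all $m\ge0$ and $\theta<1$,
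$$|\nabla^mF|\le C_m,\qquad|\nabla^mF(x;y)-\nabla^mF(x;y')|\le C_{m,\theta}\,e^{-\theta(y|y')_x}. \tag{5.1}$$
Given the first bound, interpolation reduces the second to the case $m=0$. Symbols extend to $y\in\partial X$.

Objects defined for $d(x,y)\ge1$ are extended smoothly and invariantly to $X\times X$. The choice of extension does not affect (5.1). Let $r_y$ be such an extension of $d(\cdot,y)$.

**Lemma 5.1.** *The field $\nabla r_y$ is a symbol. If $\phi(x;y)$ is smooth and invariant, and $\nu_y\cdot\nabla\phi$ agrees with a symbol $F$ for $d(x,y)\ge1$, then $\nabla\phi$ is a symbol.*

*Proof.* Let $\Xi=\nabla^m\phi$ with $m\ge1$, and differentiate $\nu\cdot\nabla\phi=F$ exactly $m$ times. By induction,
$$\nabla_\nu\Xi+\mathcal U\Xi=O(1),$$
where $\mathcal U$ is the sum of the actions of $\nabla\nu$ on the $m$ slots. By (2.1), $\mathcal U\ge1$ on the orthogonal complement of $\nu^{\otimes m}$. The remaining component, $\Xi(\nu,\dots,\nu)=\nu^{m-1}F$, is bounded. So $\nu|\Xi|^2\le-|\Xi|^2+C$, and $\Xi$ is bounded.

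The same argument applied to $|\nabla r_y|^2=1$ bounds $\nabla^mr_y$ for $m\ge3$; the case $m=2$ is Hessian comparison. With (2.1), this proves the first assertion, which is the only input needed about $\nu$.

Now let $\ell=(y|y')_x\ge4$ and $u=\phi(\cdot;y)-\phi(\cdot;y')$. Then
$$\nu_y\cdot\nabla u=H:=F(\cdot;y)-F(\cdot;y')-(\nu_y-\nu_{y'})\cdot\nabla\phi(\cdot;y').$$
At distance $t\le\ell-3$ from $x$ along $[x,y]$, we have $|H|+|\nabla H|\le Ce^{-\theta(\ell-t)}$. Integrate $\nabla_\nu\nabla u+(\nabla\nu)\nabla u=\nabla H$ along this segment. The part of $\nabla u(x)$ orthogonal to $\nu_y$ is at most
$$Ce^{-\ell}+C\int_0^\ell e^{-t}e^{-\theta(\ell-t)}\,dt\le Ce^{-\theta\ell}.$$
The radial part is $H(x)$. ∎

### 5.2. A parametrix

Let $\Theta(x,y)$ be the volume density in polar coordinates. It is symmetric in $x,y$. Hadamard's construction [Hö, §17.4], taken to order $J$, gives an invariant kernel $G_0$ on $\{d\le3\}$, holomorphic in $\kappa$, with
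$$(P-z)G_0=\delta_y+O_{C^1}(\lambda^{c-J}),\qquad|\nabla^mG_0|\le\lambda^cd^{3/2-n-m}\quad(m\le2).$$
On $\{1\le d\le3\}$, the asymptotics of the Hankel functions give
$$G_0=a_\kappa e^{\Phi_y}+O_{C^3}(\lambda^{c-J}),\qquad\Phi_y=i\kappa r_y+\sum_{j=0}^J\kappa^{-j}\phi_j(\cdot;y).$$
Here $a_\kappa$ is a nonzero multiple of $\kappa^{(n-3)/2}$, and $\phi_0=-\frac12\log\Theta$. On this shell the $\phi_j$ satisfy the transport equations
$$\nu\cdot\nabla\phi_0=-\tfrac12\Delta r,\qquad2i\,\nu\cdot\nabla\phi_{j+1}=\delta_{j0}V-\Delta\phi_j-\sum_{l=0}^j\nabla\phi_l\cdot\nabla\phi_{j-l}.$$

We use these equations to define $\phi_j$ on all of $\{d\ge1\}$. By Lemma 5.1, each $\nabla\phi_j$ is a symbol. For $d\ge1$,
$$(P-z)e^{\Phi_y}=e_y\,e^{\Phi_y},$$
where $\lambda^Je_y(x)$ is a bounded family of symbols.

We also need the crude bound $O(e^{Cd(x,y)})$ for the derivative of $\phi_j$ in $y$. As in [Bé], it holds because $\phi_j$ arises from finitely many differentiations and integrations along geodesics, and the derivatives of the geodesic flow and of the inverse exponential map grow at most exponentially.

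Gluing with a cutoff, we obtain a kernel $G(x,y)$ equal to $G_0$ for $d\le1$ and to $a_\kappa e^{\Phi_y(x)}$ for $d\ge2$. On $\{d\le7\}$ it satisfies $(P-z)G=\delta_y+O_{C^1}(\lambda^{c-J})$.

### 5.3. The linearized equation

Away from $y$, the function $e^{\Phi_y+u}$ is annihilated by $P-z$ exactly when
$$\mathcal L_yu=e_y-\nabla u\cdot\nabla u,\qquad\mathcal L_y=\Delta+2\nabla\Phi_y\cdot\nabla. \tag{5.2}$$
An approximate fundamental solution of $\mathcal L_y$ is
$$K(x,w;y)=-G(x,w)\,e^{\Phi_y(w)-\Phi_y(x)} .$$
Throughout, $d(x,y)\ge2$ and $d(w,y)\ge1$. Put
$$p=(x|y)_w,\qquad q=(w|y)_x,\qquad p+q=d(x,w).$$
For $d(x,w)\ge2$, the leading phase of $K$ is $e^{2i\kappa p}$. Thus $p$ measures how far a wave emitted at $w$ backtracks towards $y$ on its way to $x$. We forbid backtracking beyond a length $L=C_L\log\lambda$.

Fix $\alpha=1/10$. For invariant functions on $X\times X$, set
$$\|f\|=\sup|f|+\sup_{d(x,x')\le1}\frac{|f(x;y)-f(x';y)|}{d(x,x')^\alpha}+\sup e^{\alpha(y|y')_x}|f(x;y)-f(x;y')| .$$
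For vector fields use parallel transport. Let $\mathcal B$ be the Banach space of continuous invariant $f$ with $\|f\|<\infty$ that vanish for $d\le3$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\tau=1-\chi(d(x,y)-3)$. For $f\in\mathcal B$, define
$$u_y(x)=\int\chi(p-L)K(x,w;y)f(w;y)\,dw .$$
The integral is over a compact set, because $q\le d(x,y)$. Write
$$\nabla u_y=\mathcal Tf,\qquad\mathcal L_yu_y=f+\mathcal Wf+\mathcal Ef,$$
where $\mathcal E$ collects the terms in which $\chi$ is differentiated. For $d(x,w)\ge2$, direct computation gives the kernels
$$\begin{aligned}
\mathcal T&:\ \big[\chi\,(\nabla\Phi_w-\nabla\Phi_y)+\chi'\,\nabla p\big]K,\\
\mathcal W&:\ \chi\,(e_y-e_w)K,\\
\mathcal E&:\ \big[\chi'\,(\Delta p+2\nabla\Phi_w\cdot\nabla p)+\chi''\,|\nabla p|^2\big]K,
\end{aligned}$$
with $\nabla p=\frac12(\nu_w-\nu_y)$.

So the kernels of $\mathcal T$, $\lambda^J\mathcal W$ and $\mathcal E$ are sums of terms $\chi^{(i)}(p-L)\,m\,K$. By (5.1), each factor $m=m(x;w,y)$ satisfies
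$$|m|+|\nabla m|\le C\lambda e^{-q/2},\qquad|m(x;w,y)-m(x;w,y')|\le C\lambda e^{-(y|y')_x/2}. \tag{5.3}$$

**Lemma 5.2.** *Let $0\le i\le L+2$ and $l\ge0$. The integral of $|K|\,dw$ over $\{i\le p\le i+1,\ l\le q\le l+1,\ d(x,w)\ge2\}$ is at most $\lambda^ce^{l/10}$.*

*Proof.* The factor $e^{2i\kappa p}$ is bounded. The terms with $j\ge1$ contribute $O((1+p+q)/\lambda)$ to $\log K$. Hence
$$|K|\le\lambda^ce^{q/10}\exp\big(\phi_0(x;w)+\phi_0(w;y)-\phi_0(x;y)\big).$$
Let $x_t$ run along $[x,w]$. For $t\le q$ we have $(w|y)_{x_t}\ge q-t$. For $t\ge q$, both $(x|y)_{x_t}$ and $(x|x_q)_{x_t}$ are at least $t-q$. Integrating (5.1) gives
$$\begin{aligned}
\phi_0(x_q;y)-\phi_0(x;y)&=\phi_0(x_q;w)-\phi_0(x;w)+O(1),\\
\phi_0(w;y)-\phi_0(x_q;y)&=\phi_0(w;x_q)+O(1).
\end{aligned}$$
By symmetry, the exponent above is $2\phi_0(w;x_q)+O(1)$.

The point $x_q$ lies within bounded distance of the point $x'\in[x,y]$ with $d(x,x')=l$. Also, $\phi_0$ is Lipschitz in both variables. It remains to integrate $e^{2\phi_0(w;x')}$ over $\{|d(x',w)-i|\le C\}$. In polar coordinates at $x'$ this integral is $O(1)$. ∎

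**Proposition 5.3.** *Let $\|f\|\le1$. Then $\|\tau\mathcal Tf\|\le\lambda^c$ and $\|\tau\mathcal Wf\|\le\lambda^{c-J}$. Moreover $|\mathcal Ef|+|\nabla\mathcal Ef|\le\lambda^c$, and with $\ell=(y|y')_x$,*
$$|\mathcal Ef(x;y)-\mathcal Ef(x;y')|\le\lambda^c\big(e^{-2\alpha\ell}+e^{-\alpha(L+\ell)}\big).$$

*Proof.* For $d(x,w)\le2$, the kernel of $\mathcal E$ vanishes. Those of $\mathcal T$ and $\lambda^J\mathcal W$ are $O(\lambda^cd^{1/2-n})$, with gradients $O(\lambda^cd^{-1/2-n})$. Replacing $y$ by $y'$ changes them by $O(\lambda^ce^{-\ell/2}d^{1/2-n})$. This region therefore satisfies the required bounds.

For $d(x,w)\ge2$, sum Lemma 5.2 over $i$ and $l$, using (5.3). This bounds the three integrals and their $x$-gradients by $\lambda^c$.

For the dependence on $y$ we may assume that $\ell$ is large. Let $p',q'$ refer to $y'$. If $q\ge\ell/2$, then $q'\ge\ell/2-C$ by hyperbolicity. This region contributes $O(\lambda^ce^{-\ell/5})$ to both integrals.

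If $q<\ell/2$, then $|q-q'|\le C$. Along $[x,w]$ we have
$$(y|y')_{x_t}=\ell+t-(x_t|y)_x-(x_t|y')_x\ge\ell-q+|t-q|-C .$$
Integrating (5.1) gives
$$|p-p'|\le Ce^{-\ell/4},\qquad|K(x,w;y)-K(x,w;y')|\le C\lambda e^{-\ell/4}|K(x,w;y)| .$$
With (5.3), the change of the kernel contributes $O(\lambda^ce^{-\ell/4})$.

Finally, $|f(w;y)-f(w;y')|\le Ce^{-\alpha(\ell+p-q)}$, and the factor $e^{\alpha q}$ is absorbed by (5.3). This contributes $O(\lambda^ce^{-\alpha\ell})$. For $\mathcal E$ there is an extra factor $e^{-\alpha L}$, since $p\ge L-1$ there. ∎

The next estimate is where the periodicity of $X$ is essential. We postpone its proof to §5.5.

**Proposition 5.4.** *For every $B$, if $C_L$ is large enough, then $|\mathcal Ef(x;y)|\le\lambda^{-B}\|f\|$ whenever $d(x,y)\ge3$.*

### 5.4. Proof of Theorem 3

Choose $J$ large in terms of $n$, then $B$, then $C_L$. Interpolating between Propositions 5.3 and 5.4 gives $\|\tau\mathcal Ef\|\le\lambda^{-1}\|f\|$. Since $\|\tau^2e\|\le C\lambda^{-J}$, the map
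$$f\longmapsto\tau^2\big(e-\mathcal Wf-\mathcal Ef-\mathcal Tf\cdot\mathcal Tf\big)$$
is a contraction of the ball $\|f\|\le\lambda^{1-J}$ in $\mathcal B$. Its fixed point is holomorphic in $\kappa$.

The corresponding $u_y$ solves (5.2) for $d\ge4$, and its gradient there is $O(\lambda^{c-J})$. By Lemma 5.2, $u_y$ itself is $O(\lambda^{c-J})$ for $d\le7$. By Schauder estimates, $u_y$ is $C^2$ for $d>4$, with $C^2$ norm $O(\lambda^{c-J})$ on $\{5\le d\le6\}$. Put
$$\tilde u_y=\big(1-\chi(d-5)\big)u_y,\qquad h_y=a_\kappa e^{\Phi_y+\tilde u_y},\qquad G_1(x,y)=G(x,y)e^{\tilde u_y(x)} .$$

Property (a) follows from (5.1) and Proposition 5.3. The first and last assertions of (b) hold by construction. Moreover
$$(P-z)G_1=\delta_y+\mathcal R,\qquad|\mathcal R(x,y)|\le\lambda^{-1}1_{d\le6}.$$

We have $|h_y|\le\lambda^ce^{\phi_0+(C/\lambda-\operatorname{Im}\kappa)d}$. Hence $h_y\in L^2$ when $\operatorname{Im}\kappa>\frac12\lambda^{-1/2}$. For such $\kappa$ and compactly supported $\varphi$, essential self-adjointness gives
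$$h_y=R(z)(P-z)h_y,\qquad G_1\varphi=R(z)(1+\mathcal R)\varphi .$$
Both identities are holomorphic in $L^2_{\rm loc}$, so they persist for all $\operatorname{Im}\kappa>0$ in the disc. The first one completes (b).

The second one gives
$$R(z)\varphi=G_1\tilde\varphi,\qquad\tilde\varphi=\sum_{j\ge0}(-\mathcal R)^j\varphi .$$
The $j$-th term is $O((C/\lambda)^j)$ and is supported within distance $6j$ of the support of $\varphi$. So $\tilde\varphi$ decays at an exponential rate which tends to infinity with $\lambda$.

On the other hand, $\operatorname{Re}\zeta_y$ is bounded and satisfies (a) with constants independent of $\lambda$. Integrating from $o$ gives
$$|h_y(x)/h_o(x)|\le Ce^{Cd(o,y)},\qquad|h_o(x)|^{\pm1}\le\lambda^ce^{Cd(o,x)}.$$
Thus $G_1\tilde\varphi$ is holomorphic in the whole disc. The part of the integral with $d(x,y)\le2$ is $o(|h_o(x)|)$ as $x\to\infty$. By (2.2) and dominated convergence, $G_1\tilde\varphi/h_o$ extends continuously to the boundary, with values $\int b_y(\xi)\tilde\varphi(y)\,dy$. This proves (c). ∎

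### 5.5. Cancellation of the backtracking term

Let $g^t$ be the geodesic flow, $\pi$ the projection to the base point, and $v^\pm\in\partial X$ the endpoints of the geodesic of $v$. Integrals over $SM$ are taken with respect to the Liouville probability measure.

If $F$ is a symbol or belongs to $\mathcal B$, the functions $F^\pm(v)=F(\pi v;v^\pm)$ are Hölder on $SM$, with a fixed exponent $s_0>0$. This is because two geodesics starting $\delta$-close stay close for a time comparable to $\log(1/\delta)$.

We use Liverani's theorem [Li, Theorem 2.4 and the display following it]. Fix a small $s<s_0$. Let $|\varphi|_s$ be the supremum of $|\varphi|$ plus its $s$-Hölder seminorm *along local strong stable leaves only*. There is $\varsigma>0$ such that, for $f,\varphi\in C^{s_0}(SM)$ and $t\ge0$,
$$\Big|\int f\,\varphi\circ g^t-\int f\int\varphi\Big|\le Ce^{-\varsigma t}\|f\|_{C^{s_0}}|\varphi|_s. \tag{5.4}$$
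The theorem is stated for $f\in C^1$, and this form follows by mollifying $f$.

**Lemma 5.5.** *Fix $A,B>0$. Suppose that:*

- *$\|\psi\|_{C^{s_0}}\le C/\lambda$, and each derivative of $\psi$ along the flow is bounded independently of $\lambda$;*
- *$\|F\|_{C^{s_0}}\le\lambda^A$;*
- *$\beta_r$ vanishes unless $L\le r\le2L$, with $\|\beta_r\|_{C^{s_0}}\le\lambda^A$ and $\|\partial_r^m\beta_r\|_\infty\le C_m\lambda^A$ for all $m$.*

*If $C_L$ is large enough, then*
$$\Big|\int_0^\infty e^{2i\kappa r}\int_{SM}\beta_r\,e^{\int_0^r\psi\circ g^t\,dt}\,F\circ g^r\,dv\,dr\Big|\le\lambda^{-B}.$$

*Proof.* Take an integer $k>4A+2B+4$ and a large number $D$. Put $t_0=0$ and $t_j=D^j\log\lambda$ for $1\le j\le k$, and assume $L\ge t_k$. The functions
$$\epsilon_j=\exp\Big(\int_{t_{j-1}}^{t_j}\psi\circ g^t\,dt\Big)-1$$
are bounded by $\lambda^{-1/2}$. Use the identity
$$\prod_{j=1}^k(1+\epsilon_j)=\epsilon_1\cdots\epsilon_k+\sum_{j=1}^k\epsilon_1\cdots\epsilon_{j-1}\prod_{i>j}(1+\epsilon_i).$$
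The first term contributes $O(L\lambda^{2A-k/2})$.

The $j$-th term of the sum has no weight on the time interval $[t_{j-1},t_j]$. Its integral over $SM$ is $\int f_{j,r}\,\varphi_{r-t_j}\circ g^{t_j}$, where
$$f_{j,r}=\beta_r\epsilon_1\cdots\epsilon_{j-1},\qquad\varphi_t=e^{\int_0^t\psi\circ g^{t'}dt'}\,F\circ g^t .$$
We have $\|f_{j,r}\|_{C^{s_0}}\le C\lambda^Ae^{Ct_{j-1}}$. Since stable leaves contract, $|\varphi_t|_s\le C\lambda^A$ for $t\le2L$. If $D$ is large, (5.4) replaces this integral by $\int f_{j,r}\cdot\int\varphi_{r-t_j}$, with an error $O(\lambda^{-B-1})$.

By invariance of the measure,
$$\int\varphi_t=\int e^{\int_{-t}^0\psi\circ g^{t'}dt'}F .$$
In this form, differentiation in $t$ falls only on $\psi$. So the product $\int f_{j,r}\cdot\int\varphi_{r-t_j}$ is smooth and compactly supported in $r$, and its $m$-th derivative is at most $C_m\lambda^{2A}$. Repeated integration by parts against $e^{2i\kappa r}$ finishes the proof. ∎

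*Proof of Proposition 5.4.* Let $\|f\|\le1$, and fix $x_0,y$ with $d(x_0,y)\ge3$. We choose lengths $Q\ll T\ll L$, in that order, each a large multiple of $\log\lambda$.

*Step 1: localization.* We have $|\nabla\mathcal Ef|\le\lambda^c$. So, with an error $O(\lambda^{-B-1})$, we may average $\mathcal Ef(x;y)$ against a smooth probability density $\omega(x)$ supported in a ball of radius $\lambda^{-B-c-1}$ about $x_0$.

Use polar coordinates $w=x_r$, where $x_t=\pi g^tv$ and $v\in S_xX$. Put $q(t)=(x_t|y)_x$ and $p(t)=t-q(t)$. By (2.1),
$$0\le q'(t)=\tfrac14|\nu_x-\nu_y|^2(x_t)\le e^{-2p(t)}.$$
On the support of the kernel, $r\ge L$. Insert the cutoff $\chi(q(T)-Q)$. The discarded part has $q\ge Q$, so it is $O(\lambda^ce^{-Q/3})$ by Lemma 5.2 and (5.3). On the remaining part, for $t\ge T$,
$$p(t)\ge t-Q-2,\qquad q(t)=q(T)+O(e^{-2(T-Q)}). \tag{5.5}$$

*Step 2: factorization.* Since $dw=\Theta\,dr\,dv$, we have $K\,dw=-a_\kappa e^{2i\kappa p+\Lambda}\,dr\,dv$, where
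$$\Lambda=-\phi_0(w;x)+\sum_{j\ge1}\kappa^{-j}\phi_j(x;w)+\sum_{j\ge0}\kappa^{-j}\big(\phi_j(w;y)-\phi_j(x;y)\big).$$
Let $F_j=\nu\cdot\nabla\phi_j$. Let $t\ge T$. By (5.5) and (5.1), the derivative $\frac d{dt}\phi_j(x_t;y)$ differs by $O(e^{-(t-Q)/2})$ both from $F_j^-(g^tv)$ and from $\frac d{dt}\phi_j(x_t;x)$. For $t\le r-T$ we have
$$-\tfrac d{dt}\phi_j(x_t;w)=F_j^+(g^tv)+O(e^{-(r-t)/2}).$$
Integrating these estimates gives
$$\Lambda=\Lambda_-(v)+\int_0^r\psi(g^tv)\,dt+\Lambda_+(g^rv)+O(e^{-(T-Q)/2}),$$
where
$$\begin{aligned}
\psi&=\sum_{j\ge1}\kappa^{-j}(F_j^++F_j^-),\\
\Lambda_-(v)&=-\phi_0(x_T;x)+\sum_{j\ge0}\kappa^{-j}\big(\phi_j(x_T;y)-\phi_j(x;y)\big)-\sum_{j\ge1}\kappa^{-j}\int_0^TF_j^-(g^tv)\,dt,\\
\Lambda_+(v)&=\sum_{j\ge1}\kappa^{-j}\Big(\phi_j(\pi g^{-T}v;\pi v)-\int_{-T}^0F_j^+(g^tv)\,dt\Big).
\end{aligned}$$
The function $\psi$ satisfies the assumptions of Lemma 5.5, since the $F_j$ are symbols. The functions $\Lambda_\pm$ and $q(T)$ are $O(T)$, and their $C^{s_0}$ norms are $O(e^{CT})$, uniformly in $y$.

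*Step 3: conclusion.* Write the kernel of $\mathcal E$ as $\sum_{i=1,2}\chi^{(i)}(p-L)\,m_i\,K$. Replace $\Lambda$ by its factorized form, $p$ by $r-q(T)$, $m_i(x;w,y)$ by $m_i(x;v^+,y)$, and $f(w;y)$ by $f^-(g^rv)$. The last replacement is justified by $(v^-|y)_w\ge p\ge L-1$. By Lemma 5.2, the total error is
$$O\big(\lambda^ce^Q(e^{-T/2}+e^{-\alpha L})\big).$$
Choose $Q$, then $T$, then $L$ so that this error and those of Step 1 are $O(\lambda^{-B-1})$.

What remains is a constant multiple of the integral in Lemma 5.5, with $F=e^{\Lambda_+}f^-$ and
$$\beta_r(v)=a_\kappa\,\omega(x)\,\chi(q(T)-Q)\,e^{-2i\kappa q(T)+\Lambda_-(v)}\sum_{i=1,2}\chi^{(i)}\big(r-q(T)-L\big)\,m_i(x;v^+,y).$$
The support of $\omega$ injects into $M$, so $\beta_r$ is a function on $SM$. The hypotheses of the lemma hold with an exponent $A$ that depends on $B$ and on the choice of $Q$ and $T$, but not on $C_L$, $x_0$ or $y$. Increase $C_L$ and apply the lemma with $B+1$ in place of $B$. ∎
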